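\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\indent\sc Example}

\begin{document}

\title[Surfaces with finite-dimensional $\delbar$ cohomology]
{Non-compact complex surfaces with finite-dimensional $\delbar$ cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

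\begin{abstract}
Let $M$ be an arbitrary connected non-compact complex surface. We give a necessary and sufficient condition for $H^1(M,\cO_M)$ to be of finite dimension. Such a surface either is holomorphically convex, or has at most two ends, each swept out by Levi-flat tori or nilmanifolds whose periods satisfy an exponential small divisor condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected non-compact non-singular complex surface with countable topology. As $H^q(M,\cO_M)=0$ for $q\geq 2$ \cite{Ma}, the only higher cohomology group of the structure sheaf is $H^1(M,\cO_M)$. In this paper we determine when it is of finite dimension.

By Grauert's theorem \cite{G1}, this is so if $M$ is strongly $1$-convex. Converse statements are known when $M$ is assumed to carry many holomorphic functions. The most general one we know is due to V\^aj\^aitu \cite{V}, and extends results of Siu, Laufer, and Simha: an $n$-dimensional complex space with $\dim H^q(\cO)<\infty$ for $1\leq q\leq n-1$ is Stein (resp.\ $1$-convex) if and only if it is holomorphically spreadable (resp.\ so at infinity). Without such an assumption a different phenomenon appears.

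\begin{example}\label{eg:main}
The following surfaces have no non-constant holomorphic function.\\
$(A)$ The complement of the zero section in a non-torsion unitary flat line bundle $F$ over an elliptic curve. This is a toroidal group.\\
$(B)$ The total space of such a line bundle $F$.\\
$(C)$ The complement $X\setminus D$, where $X$ is a rational surface, $D\in|K_X^{-1}|$ is a non-singular elliptic curve or a reduced cycle of rational curves, and $F:=[D]|_D$ is unitary flat and non-torsion. Here $X$ is a blow-up of $\mathbb{P}^2$ at nine points, possibly infinitely near.
\end{example}

Let $d$ be a Euclidean distance on the torus of unitary flat line bundles, and $\mathbb{I}$ the trivial bundle. Consider the condition
\begin{equation}\label{eq:dioph}
d(\mathbb{I},F^n)>\ve\delta^n\quad\text{for some }\ve,\delta>0\text{ and all }n\geq1.
\end{equation}
Kazama \cite{Ka} showed that in case $(A)$ the group $H^1(M,\cO_M)$ is of finite dimension exactly when (\ref{eq:dioph}) holds. Koike \cite{Ko} extended this to the complement of any non-singular semi-positive anticanonical divisor of a compact surface whose components have non-torsion normal bundles of degree zero. Chen, Filip, Sun, Tosatti, and Zhang \cite{CFSTZ} have since shown that the semi-positivity is automatic in case $(C)$.

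These results compute the cohomology of a surface whose geometry is given. We go in the opposite direction, and show that the mechanism found by Kazama and Koike is the only alternative to holomorphic convexity. No pseudoconvexity, compactification, K\"ahler metric, or finiteness of the topology is assumed.

We call an open set $E\subset M$ an {\it end of Grauert type} (cf.\ \cite{MST1}) if there is a proper pluriharmonic function $u\colon E\to(a,b)$, $b\leq\infty$, with the following properties. For each $t\in(a,b)$, the set $\{u\geq t\}$ is closed in $M$ and $\{u\leq t\}$ is relatively compact in $M$. Each regular level $N_t:=\{u=t\}$ is connected, and all leaves of its Levi foliation are dense in it. The periods of $d^cu$ then form a finitely generated subgroup $\Lambda\subset\R$ (Lemma \ref{lem:periods}). For generators $\lambda_1,\dots,\lambda_r$ of $\Lambda$ set
\[
\beta(\Lambda):=\limsup_{s\to+\infty}\ \frac1s\log\frac{1}{\max_j|e^{is\lambda_j}-1|}\ \in[0,\infty],
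\]
which does not depend on the generators. By a {\it nilmanifold} we mean a $2$-torus bundle over the circle with unipotent monodromy, that is, the $3$-torus or a Heisenberg manifold.

\begin{theorem}\label{thm:main}
Let $M$ be a connected non-compact complex surface. Then $\dim H^1(M,\cO_M)<\infty$ if and only if one of the following holds:\\
$(i)$ $M$ is holomorphically convex, and its Remmert reduction is either a modification of a normal Stein surface with only finitely many non-rational singular points, or a fibration over an open Riemann surface with general fiber $\mathbb{P}^1$.\\
$(ii)$ $M$ is the union of a compact set and one or two disjoint ends of Grauert type. For each of these ends, the regular levels of $u\colon E\to(a,b)$ are nilmanifolds, and
\[
\beta(\Lambda)<\infty\ \text{ if }\ b=\infty,\qquad \beta(\Lambda)=0\ \text{ if }\ b<\infty.
\]
\end{theorem}

In particular, Grauert's finiteness theorem has the following converse.

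\begin{corollary}\label{cor:main}
A connected non-compact complex surface $M$ such that $H^1(M,\cO_M)$ is of finite dimension is weakly $1$-complete. It is holomorphically convex if it has a non-constant holomorphic function, and Stein if it has a smooth strictly plurisubharmonic function.
\end{corollary}

When the ends have infinite length, we can list the surfaces.

\begin{theorem}\label{thm:list}
Let $M$ be a connected non-compact complex surface without $(-1)$-curves. Assume that $M$ is not holomorphically convex and that every bounded plurisubharmonic function on $M$ is constant. Then $\dim H^1(M,\cO_M)<\infty$ if and only if $M$ is biholomorphic to one of the surfaces in Example \ref{eg:main} with $F$ satisfying $(\ref{eq:dioph})$. Among these, $H^1(M,\cO_M)=0$ holds exactly for the surfaces of type $(C)$.
\end{theorem}

The main difficulty is to obtain any geometry from the cohomological hypothesis when $\cO(M)=\C$. In this case, closedness of the range of $\delbar$ is a Poincar\'e inequality. We show that the set on which this inequality holds is pseudoconvex, and that a dual construction gives pseudoconvex neighborhoods of infinity. The harmonic measure of the region between the two is pluriharmonic, and this produces the ends of Grauert type. We then show that a handle in a leaf is incompatible with finite dimensionality, uniformize the leaves simultaneously, and analyze the critical levels.

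Several tools come from earlier work. The pluriharmonicity rests on Gromov's cut-off argument \cite{Gro}, which we run with a Gauduchon metric. Our comparison of two pluriharmonic functions is in the spirit of Napier and Ramachandran \cite{NR}. Surfaces of Grauert type were studied by Mongodi, Slodkowski, and Tomassini \cite{MST1,MST2}, who start from a real analytic plurisubharmonic exhaustion. Leafwise cohomology classes carried by handles appear in \cite{AH}, and the uniformization of linear foliations of tori in \cite{Gl}. The Laurent series estimates in \S5 are of the same kind as those in \cite{Ka} and \cite[\S\S4, 5]{Ko}.

The paper is organized as follows. \S2 contains preliminaries. In \S3 we show that a surface with $\dim H^1(M,\cO_M)<\infty$ is holomorphically convex or has ends of Grauert type. In \S4 we derive the conditions on the levels and on the periods. In \S5 we construct normal forms and estimate the cohomology of slabs. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in \S6. In \S7 we discuss examples and prove Theorem \ref{thm:list}.

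\section{Preliminaries}

\subsection{Notation}\label{section:notation}
We put $d^c=i(\delbar-\del)$, so that $d^c\re w=d\im w$ for holomorphic $w$. A {\it test form} is a smooth form with compact support. A compact set $L\subset M$ is {\it filled} if no component of $M\setminus L$ is relatively compact. The union of a compact set and the relatively compact components of its complement is a filled compact set.

A {\it Hartogs pair} $(H,\Delta)$ in $M$ is the image of the pair $(\{|z_1|<r\}\cup\{|z_2|>r\},\ \text{unit bidisc})$, $0<r<1$, under an injective holomorphic map of the bidisc. By Oka's theorem, an open set $W\subset M$ is locally Stein if and only if $H\subset W$ implies $\Delta\subset W$ for all Hartogs pairs. We then say that $W$ is {\it locally pseudoconvex}.

By the maximum principle, a continuous psh (plurisubharmonic) function is constant on any compact Levi-flat hypersurface with dense leaves. Thus, on a connected region swept out by such regular levels of a pluriharmonic function $u$, every real pluriharmonic function is affine in $u$ and every holomorphic function is constant.

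\subsection{Duality}

\begin{lemma}\label{lem:dual}
Assume that $h:=\dim H^1(M,\cO_M)<\infty$.\\
$(i)$ There are $\delbar$-closed test $(2,1)$-forms $e_1,\dots,e_h$ with the following properties. A smooth $\delbar$-closed $(0,1)$-form orthogonal to all $e_j$ is $\delbar$-exact. A $\delbar$-closed $(2,1)$-current $\alpha$ with compact support equals $\sum c_je_j+\delbar\sigma$, where $\sigma$ has compact support and the $c_j$ are the values of $\alpha$ on $h$ fixed smooth forms.\\
$(ii)$ For each compact set $K$ there are a compact set $L$ and constants $m,C$ such that
\begin{equation}\label{eq:poincare}
\inf_{g\in\cO(M)}\sup_K|f-g|\leq C\|\delbar f\|_{C^m(L)}\qquad(f\in C^\infty(M)).
\end{equation}
$(iii)$ For each compact set $K$ there is a filled compact set $L$ with the following property. Every compactly supported $(2,1)$-current $\alpha$ with $\operatorname{supp}\delbar\alpha\subset K$ equals $\alpha'+\delbar\sigma$, where $\operatorname{supp}\alpha'\subset L$ and $\sigma$ has compact support.
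\end{lemma}

\begin{proof}
The operator $\delbar$ has closed range on functions since $h<\infty$, and it maps the $(0,1)$-forms onto the $(0,2)$-forms. Hence $(i)$ is Serre duality \cite{S}, and $(ii)$ is the open mapping theorem.

For $(iii)$, apply $(ii)$ to a compact neighborhood of $K$. Enlarge $L$ so that it is filled and contains this neighborhood and the supports of the $e_j$. The distribution $\delbar\alpha$ annihilates $\cO(M)$. By (\ref{eq:poincare}) and interior elliptic estimates, $|\langle\delbar\alpha,f\rangle|\leq C'\|\delbar f\|_{C^{m'}(L)}$, where only $C'$ and $m'$ depend on $\alpha$. The Hahn--Banach theorem gives a current $\alpha''$ supported in $L$ with $\delbar\alpha''=\delbar\alpha$. Now apply $(i)$ to $\alpha-\alpha''$.
\end{proof}

\begin{lemma}\label{lem:BM}
Let $(H,\Delta)$ be a Hartogs pair, and $B$ a $(0,1)$-current on $\Delta$ such that $\delbar B$ is a non-zero Dirac mass at a point $\zeta\in\Delta$. Then $B$ is not $\delbar$-exact on $H$.
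\end{lemma}

\begin{proof}
We may assume $\zeta\notin H$, and center the coordinates at $\zeta$. Up to a constant factor and a current exact on $\Delta$, we have $B=(\bar z_1d\bar z_2-\bar z_2d\bar z_1)/|z|^4$. If $B=\delbar\vp$ on $H$, then $g_1:=\bar z_1/|z|^2+z_2\vp$ and $g_2:=\bar z_2/|z|^2-z_1\vp$ are holomorphic on $H$, and $z_1g_1+z_2g_2=1$. This identity extends to $\Delta$, which is absurd at $\zeta$.
\end{proof}

\subsection{Harmonic measures of locally pseudoconvex sets}

No regularity of the boundary is assumed in the following lemma.

\begin{lemma}\label{lem:ph}
Let $W\Subset M$ be a locally pseudoconvex open set, and $v_0\colon M\to[0,1]$ a smooth function which is locally constant near $\del W$. Then there is a pluriharmonic function $v\colon W\to[0,1]$ such that $v-v_0$ belongs to the Sobolev space $W^{1,2}_0(W)$.
\end{lemma}

\begin{proof}
There is a Hermitian metric $\omega$ near $\overline W$ with $dd^c\omega=0$. Indeed, take any metric $\omega_0$, and let $\omega=g\omega_0$, where $g>0$ is the Green function of the adjoint of $f\mapsto dd^cf\wedge\omega_0$ on a larger smoothly bounded domain, with pole outside $\overline W$.

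There is also a smooth exhaustion function $\rho\geq1$ of $W$ with $dd^c\rho\geq-C\omega$. To see this, take finitely many coordinate balls $B_j'\Subset B_j\Subset B_j''$ such that the $B_j'$ cover $\overline W$. The functions $\rho_j:=-\log\operatorname{dist}(\cdot,\del(W\cap B_j''))$ are continuous and psh, and $\rho_j-\rho_k$ is bounded on $W\cap B_j\cap B_k$. Let $\chi_j$ be a cut-off function supported in $B_j$ and equal to $1$ on $B_j'$. For large $A$, the function $x\mapsto\max_{j:\,x\in B_j}(\rho_j+A\chi_j)(x)$ is a continuous exhaustion whose Levi form is bounded below. Richberg's theorem \cite[I.5.E]{D} gives $\rho$. Now
\[
\omega':=(C+1)\omega+dd^c(\rho-\log\rho)\ \geq\ \omega+\rho^{-2}d\rho\wedge d^c\rho
\]
satisfies $dd^c\omega'=0$, and $|d\log\rho|_{\omega'}$ is bounded.

Exhaust $W$ by smoothly bounded open sets $W_k$ containing $W\cap\operatorname{supp}dv_0$. Solve $dd^cv_k\wedge\omega'=0$ on $W_k$ with $v_k=v_0$ on $\del W_k$. Then $0\leq v_k\leq1$. For $\vp:=v_k-v_0$, Stokes' theorem gives $\int_{W_k}dd^c(\vp^2)\wedge\omega'=0$. Hence
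\[
\int_{W_k}d\vp\wedge d^c\vp\wedge\omega'=\int_{W_k}\vp\,dd^cv_0\wedge\omega'
\]
is bounded independently of $k$. A subsequence of $v_k$ therefore converges to a function $v$ with $dd^cv\wedge\omega'=0$ and $dv\in L^2(\omega')$. As $\omega'\geq\omega$, we have $v-v_0\in W_0^{1,2}(W)$.

The form $dd^cv$ is primitive, hence anti-self-dual. Let $\eta:=\chi(R^{-1}\log\rho)$, where $\chi$ is a cut-off function equal to $1$ near $0$. With norms taken in $L^2(\omega')$,
\[
\|\eta\,dd^cv\|^2=-\int\eta^2(dd^cv)^2=2\int\eta\,d\eta\wedge d^cv\wedge dd^cv\leq\frac{C'}{R}\|dv\|\,\|\eta\,dd^cv\|.
\]
Letting $R\to\infty$, we obtain $dd^cv=0$.
\end{proof}

\section{Some consequences from $\dim H^1(M,\cO_M)<\infty$}

Throughout this section we assume that $h=\dim H^1(M,\cO_M)<\infty$.

\subsection{The case where $\cO(M)\neq\C$}

\begin{proposition}\label{prop:convex}
If $M$ has a non-constant holomorphic function $f$, then $M$ is holomorphically convex.
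\end{proposition}

\begin{proof}
Let $C$ be a non-compact irreducible component of a fiber $Y=\{f=c\}$, the fiber being given its possibly non-reduced structure. The sections of $\cO_Y$ supported in $C$ form a coherent sheaf with Stein support, which equals $\cO_Y$ at general points of $C$. So $\cO(Y)$ restricts to an infinite-dimensional space of functions on $C$. The cokernel of $\cO(M)\to\cO(Y)$ embeds in $H^1(M,\cO_M)$. Hence some element of $\cO(M)$ is non-constant on $C$.

If there is no such $C$, put $\Phi:=f$. Otherwise, take $g\in\cO(M)$ non-constant on one of them. Then $df\wedge dg\not\equiv0$, so $(f,g)$ contracts only countably many irreducible curves. By Baire's theorem, some $g'\in\cO(M)$ is non-constant on all the non-compact ones among them. Put $\Phi:=(f,g,g')$.

In both cases, all irreducible components of the fibers of $\Phi$ are compact. By Lemma \ref{lem:chain} below, so are all connected components. Therefore $\Phi$ has a Stein factorization \cite{C}: it is the composition of a proper surjection $\pi\colon M\to M'$ with $\pi_*\cO_M=\cO_{M'}$ and a holomorphic map with discrete fibers. Thus $M'$ is holomorphically spreadable, of dimension at most $2$, and $H^1(M',\cO_{M'})$ embeds in $H^1(M,\cO_M)$. By the theorem of V\^aj\^aitu quoted in \S1, $M'$ is Stein.
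\end{proof}

\begin{lemma}\label{lem:chain}
A connected union of compact irreducible components of a fiber of $f$ is compact.
\end{lemma}

\begin{proof}
Otherwise there are distinct compact components $C_1,C_2,\dots$ of a fiber such that each $Z_n:=C_1\cup\dots\cup C_n$ is connected. Let $K$ be a compact neighborhood of $C_1$, and take $L$ as in Lemma \ref{lem:dual} $(iii)$. Fix $n$ with $C_n\not\subset L$.

As $Z_n$ is not a whole connected component of the fiber, its intersection matrix is negative definite by Zariski's lemma. So $Z_n$ is the exceptional set of arbitrarily small strongly pseudoconvex neighborhoods $G$ \cite{G2}. Choose $G$ with a closed curve $\Gamma\subset G\cap K$ which meets $Z_n$ only at one general point of $C_1$, transversally. Take divisors $D,A$ supported in $Z_n$ and $k>0$ such that $(D+k\Gamma)\cdot C_j=0$ and $A\cdot C_j\geq2$ for $j\leq n$. All coefficients of $D$ are positive. After multiplying $D$ and $k$ by a large integer, $D+A$ is effective.

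The line bundle $\mathcal L:=[D+k\Gamma+A]$ has degree at least $2$ on each $C_j$. Hence $H^1(G,K_G\otimes\mathcal L)=0$ \cite{GR}, and $\omega_{C_n}\otimes\mathcal L$ has a non-zero section by the Riemann--Roch theorem. This section lifts to $K_G\otimes\mathcal L\otimes[C_n]$. We obtain a meromorphic $2$-form $s$ on $G$, holomorphic off $Z_n\cup\Gamma$, which has a pole along $C_n$.

Let $[s]$ be its principal value current, and $\chi$ a test function on $G$ equal to $1$ near $Z_n$. The current $\alpha:=\chi\,\delbar[s]$ is supported in $Z_n\cup\Gamma$, and $\delbar\alpha$ is supported in $\Gamma\subset K$. Write $\alpha=\alpha'+\delbar\sigma$ as in Lemma \ref{lem:dual} $(iii)$. Then $\sigma$ is holomorphic on $M\setminus(L\cup Z_n)$. This set has no relatively compact component, so $\sigma$ vanishes on it. Near a point of $C_n\setminus L$, the current $[s]-\sigma$ is therefore a holomorphic form which equals $s$ off $Z_n$. This contradicts the presence of the pole.
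\end{proof}

\subsection{The case where $\cO(M)=\C$}

In this subsection we show the following.

\begin{proposition}\label{prop:ends}
If $\cO(M)=\C$, then $M$ is the union of a compact set and one or two disjoint ends of Grauert type.
\end{proposition}

Fix $p\in M$. For $K\ni p$, the left side of (\ref{eq:poincare}) may now be replaced by $\sup_K|f-f(p)|$. Let $L_0$ be the union of a closed ball around $p$, the corresponding set $L$, and the supports of the $e_j$. We call a connected relatively compact open set $U\supset L_0$ {\it large}. Applying (\ref{eq:poincare}) to a cut-off of a holomorphic function, we see that $\cO(U)=\C$ for every large $U$.

\begin{lemma}\label{lem:P}
Every compact set is contained in a connected, relatively compact, locally pseudoconvex open set $P$. One can choose $P$ so that every test $(0,2)$-form supported outside some fixed compact set equals $\delbar B$, with $B$ smooth on $M$ and $\delbar$-exact on $P$.
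\end{lemma}

\begin{proof}
Let $G\supset L_0$ be a relatively compact smoothly bounded open set with $\overline G$ filled. Let $P$ be the union of all open sets $V$ for which an estimate
\begin{equation}\label{eq:defP}
\sup_V|f-f(p)|\leq C\|\delbar f\|_{C^m(Q)}\qquad(f\in C^\infty(M))
\end{equation}
holds for some $C$, $m$, and compact $Q\subset G$. Testing with bump functions shows that $P\subset G$. By (\ref{eq:poincare}), $P$ contains any given connected compact set if $G$ is large enough.

Let $\nu$ be a test $(0,2)$-form or a Dirac mass, supported in $M\setminus G$. As $H^2(M,\cO_M)=0$, we can write $\nu=\delbar B$ with $B$ smooth wherever $\nu$ is; for a Dirac mass, start from a cut-off of the Bochner--Martinelli form. Adding a smooth closed form, we make $B$ orthogonal to the $e_j$. We claim that $B$ is exact on $P$.

Let $\alpha=\sum c_je_j+\delbar\sigma$ be a closed $(2,1)$-current with compact support in $G$. The current $\sigma$ has compact support and is holomorphic outside a compact subset of $G$. So it vanishes on $M\setminus\overline G$, and hence near $\del G$. Thus $\langle\alpha,B\rangle=0$. By the Hahn--Banach theorem, $B|_G$ is the limit in $C^\infty(G)$ of forms $\delbar f_k$, and we may take the $f_k$ to be test functions. By (\ref{eq:defP}), $f_k-f_k(p)$ converges locally uniformly on $P$. The limit is a primitive of $B$, which proves the claim.

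Let $(H,\Delta)$ be a Hartogs pair with $H\subset P$. The claim and Lemma \ref{lem:BM} show that $\Delta\subset G$. Apply the Cauchy--Pompeiu formula to $f-f(p)$ on the discs $\{z_1=\text{const},\ |z_2|\leq r'\}$, $r<r'<1$, whose boundaries lie in $H$. This gives (\ref{eq:defP}) near every point of $\Delta$. So $P$ is locally pseudoconvex, and we pass to a connected component.
\end{proof}

\begin{lemma}\label{lem:L}
Every large open set $U$ is contained in a filled compact set $L$ such that $M\setminus L$ is locally pseudoconvex.
\end{lemma}

\begin{proof}
Call a test $(0,2)$-form $\nu$ on $M\setminus\overline U$ {\it trivial} if $\nu=\delbar B$ with $B$ smooth on $M$ and $B=\delbar\vp$ on $U$. Let $D$ be the union of all open subsets of $M\setminus\overline U$ on which all test forms are trivial. By a partition of unity, all test forms on $D$ are trivial. By Lemma \ref{lem:P}, $M\setminus D$ is compact. It suffices to show that $D$ is locally pseudoconvex, since we can then discard its relatively compact components.

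Let $(H,\Delta)$ be a Hartogs pair with $H\subset D$, and suppose that there is a point $z\in\Delta\cap U$. As $\cO(U)=\C$, there is a point $z'\in U\setminus\Delta$. By (\ref{eq:poincare}) and the Hahn--Banach theorem, there is a compactly supported $(2,1)$-current $\alpha$ with $\langle\alpha,\delbar f\rangle=f(z)-f(z')$ for all $f\in C^\infty(M)$. For a test form $\nu$ on $D$, with $B$ and $\vp$ as above, set
\[
\sigma(\nu):=\langle\alpha,B\rangle-\vp(z)+\vp(z').
\]
This is well defined. Indeed, if $\nu=0$, then $B$ is closed and orthogonal to the $e_j$. So $B=\delbar f$ on $M$, and $f-\vp$ is constant because $\cO(U)=\C$.

For a compact set $Q\subset D$, the triples $(\nu,B,\vp)$ with $\operatorname{supp}\nu\subset Q$ form a Fr\'echet space, which maps onto the space of test forms supported in $Q$. By the open mapping theorem, $\sigma$ is a current on $D$. For a test $(0,1)$-form $\gamma$ on $D$, the choice $B=\gamma$, $\vp=0$ gives $\sigma(\delbar\gamma)=\langle\alpha,\gamma\rangle$. Thus $\alpha$ is $\delbar$-exact on $H$, whereas $\delbar\alpha|_\Delta$ is a Dirac mass at $z$. After division by $dz_1\wedge dz_2$, this contradicts Lemma \ref{lem:BM}.

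Hence $\Delta\cap\overline U=\emptyset$. Every test $(0,2)$-form on $\Delta$ equals $\nu'+\delbar\gamma$ with test forms $\nu'$ on $H$ and $\gamma$ on $\Delta$: take the Cauchy transform in $z_2$ and cut it off near $|z_2|=1$. So it is trivial, and $\Delta\subset D$.
\end{proof}

From now on we fix a large open set $U$.

\begin{lemma}\label{lem:minimal}
Let $u$ be pluriharmonic on an open set $W$ disjoint from $U$, and $c$ a regular value. If a leaf of $\{u=c\}$ is relatively compact in $W$, then the component of $\{u=c\}$ containing it is compact and has dense leaves.
\end{lemma}

\begin{proof}
First, there is no compact leaf. Near such a leaf, $u=\re w$ for a holomorphic submersion $w$ with compact fibers. Some non-trivial linear combination of the principal parts $(w-c_j)^{-1}$, $0\leq j\leq h$, along $h+1$ of these fibers is realized by a meromorphic function on $M$. This contradicts $\cO(U)=\C$.

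Let $Z$ be a minimal compact saturated subset of the closure of the given leaf. Let $\phi_s$ be the local flow of a vector field $X$ on $\{u=c\}$ with $d^cu(X)=1$. It preserves $d^cu$, hence the foliation. As $Z$ is not a compact leaf, $\phi_s(Z)$ meets $Z$ for arbitrarily small $s\neq0$, and then $\phi_s(Z)=Z$ by minimality. The set of small $s$ with $\phi_s(Z)=Z$ is closed and stable under addition and change of sign, so it contains an interval around $0$. Therefore $Z$ is open in $\{u=c\}$, and is the required component.
\end{proof}

Call a compact connected hypersurface $N$ {\it admissible} if it is a regular level of a pluriharmonic function $u_N$ on a neighborhood disjoint from $U$. By Lemma \ref{lem:minimal}, $N$ and the nearby levels have dense leaves.

\begin{lemma}\label{lem:exh}
Every compact set $K$ is contained in a relatively compact domain with filled closure which is bounded by admissible hypersurfaces.
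\end{lemma}

\begin{proof}
{\it Step 1.} Consider sets $U\subset L\subset P$ as in Lemmata \ref{lem:L} and \ref{lem:P}, and put $W:=P\setminus L$. Let $u_0$ be smooth with values in $[0,1]$, equal to $0$ near $L$ and to $1$ near $M\setminus P$. The boundary of each component $W_0$ of $W$ meets $L$, as $P$ is connected, and meets $\del P$, as $L$ is filled. So $W_0$ meets the compact set $\{u_0=1/2\}$, and $W$ has finitely many components.

Let $u$ be given by Lemma \ref{lem:ph}. We claim that it is non-constant on each $W_0$. If $u=c$ on $W_0$, then $(c-u_0)1_{W_0}\in W^{1,2}(M)$. If $c\neq0$, it follows that $1_{W_0}\in W^{1,2}_{\rm loc}(P)$. So $1_{W_0}$ is constant almost everywhere on $P$, which is false. If $c=0$, then likewise $1_{W_0}\in W^{1,2}_{\rm loc}(M\setminus L)$. So $W_0$ is dense in a component of $M\setminus L$, which is impossible since $L$ is filled.

{\it Step 2.} Choose two such pairs $(L,P)$ and $(L',P')$ with $P'\Subset P$ and such that $L'$ contains a connected neighborhood of $K\cup L$. Then $W':=P'\setminus L'\Subset W$. Let $u$ and $v$ be the functions of Step 1 on $W$ and $W'$. Extend $v$ by its boundary datum $v_0$. Then $v\in W^{1,2}_{\rm loc}(M)$, and $dv=0$ almost everywhere off $W'$.

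The form $\Xi:=d^cv\wedge du\wedge d^cu=-d(u\,d^cv\wedge d^cu)$ is exact and square integrable on $W'$. As $v-v_0\in W_0^{1,2}(W')$ and $dv_0$ has compact support in $W'$,
\[
\int_{W'}dv\wedge\Xi=\int_{W'}d(v-v_0)\wedge\Xi+\int_{W'}dv_0\wedge\Xi=0.
\]
The integrand on the left is a positive multiple of $|\del u\wedge\del v|^2$. Hence $\del u\wedge\del v=0$ almost everywhere on $W$. So $v$ is independent of $z$ in every bidisc chart $(z,w)$ with $u=\re w$.

Let $\mathcal G$ be the set of points near which $v$ agrees almost everywhere with a pluriharmonic function with values in $(0,1)$. Then $W'\subset\mathcal G\subset\overline{W'}$. By the above, $\mathcal G\cap\{du\neq0\}$ is a union of leaves, on each of which $v$ is constant.

{\it Step 3.} In a component of $W'$, take a point $x$ such that $u(x)$ is a regular value. The leaf through $x$ lies in $\mathcal G$, so Lemma \ref{lem:minimal} applies. The component of the level through $x$ is compact, and it and the nearby levels have dense leaves. Therefore $v$ is a function of $u$ near $x$, hence affine in $u$ near $x$, hence affine in $u$ on the whole component of $W'$.

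It follows that $dv$ is bounded, so we may take $v$ Lipschitz on $M$. Since $v-v_0\in W_0^{1,2}(W')$, we have $v=v_0$ on $M\setminus W'$ outside a set of capacity zero. So the relatively closed subset $\{0<v<1\}\setminus W'$ of $\{0<v<1\}$ has capacity zero, and is removable for bounded harmonic functions. Thus $v$ is smooth and pluriharmonic on $\{0<v<1\}$. For a regular value $c\in(0,1)$, take the component of $\{v<c\}$ containing $K$, and add the relatively compact components of its complement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ends}]
Let $W$ be a relatively compact connected domain bounded by admissible hypersurfaces $N_1,\dots,N_l$, with $l\geq2$. Lemma \ref{lem:ph} gives pluriharmonic functions $v_j$ with boundary values $1$ on $N_j$ and $0$ on the other components. Each of them is affine in $u_{N_k}$ near each $N_k$. The linearly independent functions $v_2,\dots,v_l$ vanish on $N_1$, so they are proportional near $N_1$, and hence on $W$. Therefore $l=2$, and $u_{N_1}$ continues to a pluriharmonic function near $\overline W$ which is constant on $N_2$.

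Take an exhaustion $U\subset M_1\Subset M_2\Subset\cdots$ by domains as in Lemma \ref{lem:exh}. Then $\del M_1$ has at most two components. Each component of $M_k\setminus\overline{M_1}$ has boundary points on both $\del M_1$ and $\del M_k$. So it has exactly one boundary component in each.

Fix a component $N$ of $\del M_1$, and let $E_k$ be the component of $M_k\setminus\overline{M_1}$ adjacent to it. Normalize $u_N$ to vanish on $N$ and to increase outwards. It continues to a function $u$ on $E:=\bigcup_kE_k$, with a constant value $b_k$ on $\del E_k\setminus N$. By the maximum principle, $E_k=\{0<u<b_k\}$. So $u\colon E\to(0,\lim b_k)$ is proper. The components of a regular level $\{u=t\}$ are admissible. The set $\{u<t\}$ is connected by the minimum principle, so by the first paragraph the level is connected. Thus $E$ is an end of Grauert type, and these ends cover $M\setminus\overline{M_1}$.
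\end{proof}

\section{Leaves and periods of an end of Grauert type}

In this section $u\colon E\to(a,b)$ is an end of Grauert type of $M$. We denote by $\theta$ the restriction of $d^cu$ to a regular level.

\subsection{Preliminary observation on critical levels}\label{section:crit}
The connected components of the analytic set ${\rm Cr}:=\{\del u=0\}$ are compact, and the critical values of $u$ are discrete. A compact irreducible curve in $E$ is tangent to $\ker\del u$. It meets ${\rm Cr}$, since otherwise the nearby leaves would be compact. So each level contains only finitely many such curves.

By a {\it critical locus} we mean a connected component $Z$ of the union of ${\rm Cr}$ and all compact curves in $E$. Near $Z$ we have $u=\re w$, with $w$ holomorphic and equal to a constant $w_0$ on $Z$. As the nearby fibers of $w$ are not compact, $\{w=w_0\}$ has other branches meeting $Z$. These are reduced and are not contained in compact curves. Hence $Z$ is a point or has negative definite intersection matrix (cf.\ \cite[\S2]{MST2}), and it contracts to a normal point.

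Let $T_Z$ be the part of the preimage of a small closed ball around this point on which $|\re(w-w_0)|\leq\delta$ and $|\im(w-w_0)|\leq\delta$, with $\delta$ small. By the Milnor--L\^e theorem \cite{Le}, $w$ is a locally trivial fibration of $T_Z$ over the punctured square, and of the spherical part of its boundary over the whole square. The Milnor fibers are connected, because $\{w=w_0\}$ has a reduced branch.

\begin{lemma}\label{lem:periods}
The period group of $\theta$ on any regular level equals $\Lambda$. In particular, $\Lambda$ is free of finite rank $r\geq2$.
\end{lemma}

\begin{proof}
It suffices to compare $S:=u^{-1}([c-\delta,c+\delta])$ with $N_{c\pm\delta}$ for a critical value $c$. Outside the tubes $T_Z$, the function $u$ is a trivial fibration of $S$, compatibly with the boundaries of the tubes. Given a loop in $S$, push its arcs outside the tubes into $N_{c\pm\delta}$. Replace the arcs inside by arcs in the connected sets $T_Z\cap N_{c\pm\delta}$. The period does not change, since $w$ is single-valued on $T_Z$. Finally, $r\geq2$ because the leaves are not compact.
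\end{proof}

Let $\widetilde E\to E$ be the covering with group $\Lambda$ defined by the periods. On it $u=\re w$, with $w$ holomorphic and $w\circ\lambda=w+i\lambda$ for $\lambda\in\Lambda$. Fix a basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$. Choose a smooth map $y\colon\widetilde E\to\R^r$ with $y\circ\lambda=y+k$ for $\lambda=\sum k_j\lambda_j$. As the covering is trivial near the critical loci, we may take $y$ locally constant near their preimages. The map $(u,y)\colon\widetilde E\to(a,b)\times\R^r$ is proper.

\subsection{Topology of the levels}

\begin{lemma}\label{lem:tischler}
The fibers of $w$ over a regular level $N$ are connected and are mapped isomorphically onto the leaves of $N$. They are planar if and only if $N$ is a nilmanifold. In this case, either $r=2$ and they are cylinders, or $r=3$ and they are planes.
\end{lemma}

\begin{proof}
We use Tischler's argument \cite{T}. Take a vector field $X$ on $N$ with $\theta(X)=1$. Put $\theta':=\theta+\sum(\lambda_j'-\lambda_j)dy_j$, with rational $\lambda_j'$ so close to $\lambda_j$ that $\theta'(X)>0$. Then $\theta'$ defines a fibration of $N$ over the circle, with connected fiber $Y$.

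On the preimage $\widetilde N$ of $N$, both $\theta$ and $\theta'$ are exact, and every orbit of $X$ meets every level of either primitive exactly once. So all these levels are connected and diffeomorphic. Thus each leaf is diffeomorphic to a $\Z^{r-1}$-covering of $Y$, which has two ends if $r=2$ and one end if $r\geq3$.

If this covering is planar, it is a cylinder or a plane. Then $\pi_1(Y)$ is infinite and solvable, so $Y$ is a torus and $r\leq3$. As $N$ is orientable and $b_1(N)\geq2$, the monodromy is unipotent. Conversely, if $N$ is a nilmanifold, then $\pi_1(Y)$ is infinite and nilpotent. So $Y$ is a torus, whose infinite coverings are planar.
\end{proof}

\begin{proposition}\label{prop:planar}
If $\dim H^1(M,\cO_M)<\infty$, then every regular level $N$ is a nilmanifold.
\end{proposition}

\begin{proof}
We may assume $N=\{u=0\}$. Suppose that a leaf is not planar. Then it contains a relatively compact open set $Y_0$ with closed real test $1$-forms $a_1,a_2$ such that $\int_{Y_0}a_1\wedge a_2=1$. For a small disc $\Delta_0$ around $0$, there is a smooth embedding $Y_0\times\Delta_0\to E$ under which $w=u+is$ is the second projection. We pull back $a_1,a_2$ to this product. Let $J$ be the diameter $\{u=0\}$ of $\Delta_0$, and $I\Subset J$ an interval.

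Consider the Hilbert space of real leafwise $1$-forms on $N$ with inner product $\int_Na\wedge*a'\wedge\theta$. Let $\mathcal B$ be the closure of the space of leafwise differentials of smooth functions. For real $\vp\in L^2(I)$, let $h_\vp$ be the orthogonal projection of $\vp(s)a_1$ to $\mathcal B^\perp$. Then $\eta_\vp:=h_\vp+i*h_\vp$ is of type $(1,0)$ along the leaves, and $\int_N\eta_\vp\wedge df\wedge\theta=0$ for all smooth $f$. So
\[
\langle\alpha_\vp,B\rangle:=\int_N\eta_\vp\wedge B\wedge\theta
\]
defines a $\delbar$-closed $(2,1)$-current supported on $N$. By Lemma \ref{lem:dual} $(i)$, for $\vp$ in a closed subspace $\mathcal V\subset L^2(I)$ of finite codimension we have $\alpha_\vp=\delbar\sigma=d\sigma$, with $\sigma$ a compactly supported $(2,0)$-current. Being holomorphic off $N$, $\sigma$ vanishes on $\{u>0\}$.

Put $p_\vp(s):=\int_{Y_0\times\{is\}}\eta_\vp\wedge a_1$, so that $p_\vp\in L^2(J)$. As $h_\vp-\vp a_1\in\mathcal B$, we have $\int_Nh_\vp\wedge\psi(s)a_1\wedge\theta=0$ for all test functions $\psi$ on $J$. Hence $p_\vp=iq_\vp$ with $q_\vp$ real.

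For $\vp\in\mathcal V$, the direct image $w_*(\sigma\wedge a_1)$ is a $(1,0)$-current $P\,dw$ on $\Delta_0$. It vanishes for $u>0$, and $\del P/\del\bar w$ is a non-zero constant multiple of the measure $p_\vp\,ds$ on $J$. By Plemelj's formula, $p_\vp$ is the boundary value of a holomorphic function on $\{u<0\}\cap\Delta_0$, locally of Hardy class $H^2$. Since $p_\vp$ is purely imaginary, it is real analytic by Schwarz reflection. By the closed graph theorem, $\vp\mapsto q_\vp$ is bounded from $\mathcal V$ to $C^1(\overline I)$. So it is a compact operator from $\mathcal V$ to $L^2(I)$.

On the other hand,
\[
\|\vp\|^2=\int_Nh_\vp\wedge\vp a_2\wedge\theta\leq C\|h_\vp\|\,\|\vp\|,\qquad
\|h_\vp\|^2=\int_N\vp a_1\wedge*h_\vp\wedge\theta=-\int_I\vp q_\vp\,ds.
\]
Hence $\|\vp\|\leq C^2\|q_\vp\|_{L^2(I)}$. This is impossible for a compact operator on an infinite-dimensional space. So the leaves are planar, and Lemma \ref{lem:tischler} applies.
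\end{proof}

\subsection{The condition on the periods}

\begin{proposition}\label{prop:arith}
If $H^1(M,\cO_M)$ is Hausdorff, then $\beta(\Lambda)<\infty$. If moreover $b<\infty$, then $\beta(\Lambda)=0$.
\end{proposition}

\begin{proof}
The hypothesis gives (\ref{eq:poincare}), and $\cO(M)=\C$ by \S\ref{section:notation}. For $s\geq1$, choose $\ve(s)\in[-\pi,\pi]^r$ with $\ve_j(s)\equiv s\lambda_j$ modulo $2\pi$. The function $f_s:=\exp(sw-i\ve(s)\cdot y)$ descends to $E$, and satisfies $|f_s|=e^{su}$ and $\delbar f_s=-if_s\,\ve(s)\cdot\delbar y$.

Fix $a<t_0<t_1<t<b$, and a cut-off function $\chi(u)$ equal to $0$ for $u\leq t_0$ and to $1$ for $u\geq t_1$. Apply (\ref{eq:poincare}) to $\chi f_s$ with $K=N_{t_0}\cup N_t$. We get $t'\in(t,b)$, $m$, and $C$, independent of $s$, such that
\[
e^{st}\leq Cs^m\bigl(e^{st_1}+|\ve(s)|\,e^{st'}\bigr).
\]
Since $|\ve(s)|$ is comparable to $\max_j|e^{is\lambda_j}-1|$, it follows that $\beta(\Lambda)\leq t'-t<b-t$. If $b<\infty$, let $t\to b$.
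\end{proof}

\section{Normal forms and $\delbar$ cohomologies of slabs}

In this section $E$ is an end of Grauert type whose regular levels are nilmanifolds, and $\beta:=\beta(\Lambda)<\infty$. We rescale $u$ so that $\lambda_r=2\pi$, and put $\xi:=e^{-w}$ and $\tau_j:=e^{-i\lambda_j}$ for $j<r$. The $\tau_j$ are multiplicatively independent, and
\begin{equation}\label{eq:sd}
\max_j|\tau_j^n-1|\geq e^{-(\beta+o(1))|n|}\qquad(|n|\to\infty).
\end{equation}
A {\it regular slab} is a set $S=u^{-1}((t_0,t_1))$ without critical points, where $t_1=\infty$ is allowed. Put $S[\kappa]:=u^{-1}((t_0+\kappa,t_1-\kappa))$. We denote by $A$ and $A[\kappa]$ the corresponding annuli in the $\xi$-plane.

We will use (\ref{eq:sd}) in the following form. Let $\vp_j\in\cO(A)$, $j<r$, satisfy $\vp_j(\tau_k\xi)-\vp_j(\xi)=\vp_k(\tau_j\xi)-\vp_k(\xi)$. Then there are constants $c_j$ and $\psi\in\cO(A[\beta])$ with
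\begin{equation}\label{eq:coh}
\vp_j(\xi)=c_j+\psi(\tau_j\xi)-\psi(\xi).
\end{equation}
Indeed, for $n\neq0$ the $n$-th Laurent coefficient of $\psi$ is $\vp_{j,n}/(\tau_j^n-1)$, and we may use the index $j$ with the largest denominator.

\subsection{Uniformization of the leaves}

\begin{lemma}\label{lem:flow}
Let $[t_0,t_1]\subset(a,b)$. Along a horizontal segment in $\{t_0\leq\re w\leq t_1\}$ without critical values of $w\colon\widetilde E\to\C$, the fibers are identified by a flow which moves $y$ by at most a constant depending only on $t_0$ and $t_1$. Every fiber of $w$ without critical points is biholomorphic to $\C^*$ if $r=2$, and to $\C$ if $r=3$.
\end{lemma}

\begin{proof}
Take a real vector field $V$ on $E\setminus{\rm Cr}$ with $dw(V)=1$. As $dy$ vanishes near ${\rm Cr}$, $dy(V)$ is bounded over $[t_0,t_1]$. As $(u,y)$ is proper, the flow of $V$ exists along the segment. This proves the first assertion.

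In particular, by Lemma \ref{lem:tischler}, a fiber without critical points is a cylinder or a plane, even if it lies over a critical level. On it, $y$ is proper and Lipschitz for a Hermitian metric pulled back from $E$, and $\sum\lambda_jy_j$ is bounded. So its part $\{|y|\leq R\}$ is covered by $O(R^{r-1})$ translates of a fixed compact set, and has area $O(R^{r-1})$. Since $r\leq3$, the fiber is parabolic.
\end{proof}

\begin{lemma}\label{lem:unif}
The universal covering of a regular slab is $\C\times\{t_0<\re w<t_1\}$, with $w$ as the second projection.
\end{lemma}

\begin{proof}
Take a real analytic vector field $X$ on a level $N$ with $\theta(X)=1$, and let $\phi_s$ be its flow. Complexifying the orbits, we get a real analytic map $\Phi\colon N\times\{|\re\zeta|<\ve\}\to E$, holomorphic in $\zeta$, with $\Phi(x,is)=\phi_s(x)$. On coverings, $w(\Phi(x,\zeta))=w(x)+\zeta$. So $\Phi$ identifies the universal covering of a thin slab around $N$ with $\C\times\{|\re\zeta|<\ve\}$, where $\C$ is the universal covering of one leaf.

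The Beltrami coefficient of $x\mapsto\Phi(x,\zeta)$ is holomorphic in $\zeta$. As $N$ is compact, its modulus is bounded by a constant less than $1$, locally uniformly in $\zeta$. The normalized solution $f^\zeta$ of the Beltrami equation is holomorphic in $\zeta$ \cite{AB}. The function $\Phi(x,\zeta)\mapsto f^\zeta(x)$ is thus holomorphic along the leaves and along the transversal curves $x=\text{const}$. So it is holomorphic, and it maps each fiber bijectively onto $\C$.

Hence the universal covering of the given slab is a holomorphic affine line bundle over the strip. Such a bundle over an open Riemann surface is trivial.
\end{proof}

\subsection{Normal forms of regular slabs}

Let $r=2$. By Lemma \ref{lem:unif}, the preimage of $S$ in $\widetilde E$ is the product of $\C^*$ and a strip. The group $\Lambda$ preserves each of the two ends of the fibers, since it acts on $y$ by translations. As $\C^*$-bundles over $A$ are trivial,
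\begin{equation}\label{eq:rank2}
S\cong(\C^*\times A)/\langle g\rangle,\qquad g(x,\xi)=(\xi^ne^{\vp(\xi)}x,\ \tau_1\xi),
\end{equation}
with $n\in\Z$ and $\vp\in\cO(A)$. The action is proper, so for large $k$ the function $\log|x\circ g^k/x|$ has no zero on a given circle $|\xi|=e^{-t}$. Hence the mean of $\log|\xi^ne^\vp|$ on this circle is non-zero. Replacing $x$ by $1/x$ if necessary, we may write this mean as $-\mu(t)$, where
\[
\mu(t)=nt+\text{const}>0.
\]
In terms of the form $\varpi:=dx/x$ on the leaves, which is canonical up to sign,
\begin{equation}\label{eq:mu}
\mu(t)=\frac{1}{8\pi^2}\int_{N_t}i\varpi\wedge\overline\varpi\wedge\theta.
\end{equation}

\begin{proposition}\label{prop:normal}
Let $S$ be a regular slab.\\
$(i)$ If $r=2$, then $S[\beta]\cong(\C^*\times A[\beta])/\langle g\rangle$, where $g(x,\xi)=(c\,\xi^nx,\tau_1\xi)$ and $c\in\C^*$.\\
$(ii)$ If $r=3$, then $S[2\beta]\cong(\C\times A[2\beta])/\langle g_1,g_2\rangle$, where $g_j(z,\xi)=(z+b_j,\tau_j\xi)$ and $b_1,b_2$ generate a lattice in $\C$.
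\end{proposition}

\begin{proof}
For $(i)$, apply (\ref{eq:coh}) to $\vp$. For $(ii)$, note that $\pi_1(S)=\Lambda$. Dividing the universal covering by $\lambda_3$, we get an affine bundle over $A$, which is trivial. So $S=(\C\times A)/\langle g_1,g_2\rangle$ with commuting maps
\[
g_j(z,\xi)=(a_j(\xi)z+b_j(\xi),\ \tau_j\xi).
\]
Over each circle $|\xi|=\text{const}$, the action is free, proper, and cocompact.

Write $a_j=\xi^{m_j}e^{\vp_j}$. By commutativity, the function $\vp_1(\tau_2\xi)-\vp_1(\xi)-\vp_2(\tau_1\xi)+\vp_2(\xi)$ is a logarithm of $\tau_1^{m_2}\tau_2^{-m_1}$. It has mean zero, so it vanishes, and $m_1=m_2=0$. By (\ref{eq:coh}), we may assume that the $a_j$ are constant on $A[\beta]$. If $|a_j|\neq1$, then $g_j$ has an invariant continuous section over a circle, which contradicts properness. So $|a_j|=1$.

Suppose that $(a_1,a_2)\neq(\tau_1^n,\tau_2^n)$ for all $n\in\Z$. Commutativity gives $b_{1,n}(\tau_2^n-a_2)=b_{2,n}(\tau_1^n-a_1)$ for the Laurent coefficients. So any finite number of them can be removed by a change $z\mapsto z-\psi(\xi)$ with a Laurent polynomial $\psi$. Thus, for any $\ve>0$, we can achieve $|b_j|\leq\ve$ on a fixed circle. These changes and the $g_j$ preserve the product of the Lebesgue measure and the normalized measure of the circle. Let $V>0$ be the volume of the quotient. The translates of a bounded fundamental domain by $g_1^{k_1}g_2^{k_2}$, $0\leq k_j<R$, lie in $\{|z|\leq C_\ve+2\ve R\}$. Hence $R^2V\leq\pi(C_\ve+2\ve R)^2$ for all integers $R>0$, and $V\leq4\pi\ve^2$ for all $\ve$. This is absurd.

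So $a_j=\tau_j^n$ for some $n$. Replacing $z$ by $\xi^{-n}z$, we get $a_j=1$. By (\ref{eq:coh}) again, the $b_j$ become constant on $A[2\beta]$. They generate a lattice by cocompactness.
\end{proof}

\begin{lemma}\label{lem:slabcoh}
For a regular slab $S$, the restriction map $H^1(S,\cO)\to H^1(S[3\beta],\cO)$ has rank at most $1$.
\end{lemma}

\begin{proof}
Let $r=2$. As $\C^*\times A$ is Stein, $H^1(S,\cO)$ is the cokernel of $g^*-1$ on $\cO(\C^*\times A)$. Split a function as $f_++f_0+f_-$ according to the sign of the powers of $x$. Since $\mu>0$ and the rotation is uniquely ergodic, $x\circ g^k/x$ tends to $0$ exponentially and locally uniformly. So $\sum_{k\geq0}f_+\circ g^k$ and $\sum_{k<0}f_-\circ g^k$ converge, and $f_\pm$ lie in the image of $g^*-1$. By (\ref{eq:coh}), $f_0$ is equivalent to a constant over $A[\beta]$.

Let $r=3$, and use Proposition \ref{prop:normal}. Solving $\delbar$ along the annuli, we represent any class on $S[2\beta]$ by a form $\sum_n\vp_n(z)\xi^nd\bar z$, with smooth $\vp_n$ such that $\vp_n(z+b_j)=\tau_j^{-n}\vp_n(z)$. By Fourier expansion, $\del/\del\bar z$ is invertible on such functions for $n\neq0$. In every Sobolev norm, its inverse is bounded by $C/\max_j|\tau_j^n-1|$. By (\ref{eq:sd}), the form is cohomologous on $S[3\beta]$ to a constant multiple of $d\bar z$.
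\end{proof}

\subsection{Critical levels}

\begin{proposition}\label{prop:crit}
Assume that $E$ contains no $(-1)$-curve.\\
$(i)$ If $r=3$, then $u$ has no critical point.\\
$(ii)$ If $r=2$, then the critical points of $u$ are isolated, and $\mu$ extends continuously to $(a,b)$. At each critical value, its slope drops by the number of critical points on that level.\\
In particular, if $b=\infty$, then $\{u>t\}$ is a regular slab for large $t$, and $n\geq0$ on it when $r=2$.
\end{proposition}

\begin{proof}
$(i)$ Lift a tube $T_Z$ to $\widetilde E$. For $w\in[w_0-\delta,w_0)$, the Milnor fiber is a connected compact subsurface of the fiber $\ell_w$ of $w$, which is a plane. Suppose that it has more than one boundary circle. Then one of these circles, $\gamma_w$, bounds a disc $D_w\subset\ell_w$ on the side opposite to the Milnor fiber. Along a sequence $w\to w_0$, the circles $\gamma_w$ converge to the boundary $\gamma$ of one branch at $Z$.

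The flow of Lemma \ref{lem:flow} carries all $\gamma_w$ into a fixed compact subset of the plane $\ell_{w_0-\delta}$. It therefore carries all $D_w$ into a fixed compact disc. Flowing back, we see that all $D_w$ lie in a fixed compact set $Q\subset\widetilde E$.

But $\gamma$ lies on a reduced non-compact irreducible component of $\ell_{w_0}$, and bounds a disc in its normalization. So there is a path in this component which avoids the critical points, leaves $\gamma$ outwards, never returns to $\gamma$, and ends outside $Q$. Displacing it to $\ell_w$, we get a path in $D_w$ ending outside $Q$, a contradiction.

Hence the Milnor fiber is a disc. On the normal surface obtained by contracting $Z$, the reduced curve $\{w=w_0\}$ thus has Milnor number $0$, and is non-singular \cite{BG}. As it is a Cartier divisor, the surface is non-singular there and $w$ is a coordinate. Since there is no $(-1)$-curve, $Z$ is a non-critical point. This is absurd, so there is no critical locus.

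$(ii)$ By Lemma \ref{lem:flow}, $\varpi=dx/x$ is defined on every fiber of $w$ without critical points. We fix its sign by means of the two ends, which $y$ distinguishes. The form $\Omega:=\varpi\wedge dw$ is $\Lambda$-invariant and holomorphic on regular slabs.

As $x$ is injective and omits $0$, Koebe's theorem gives $|\varpi/dz|\leq4/\rho$ at the center of any coordinate disc $\{|z|<\rho\}$ in such a fiber. So $\varpi$ is locally bounded in foliation charts. It is also continuous at the points of any fiber $\ell$ without critical points. Indeed, a limit of the forms on nearby fibers has the same period $\pm2\pi i$ as $\varpi|_\ell$. By Hurwitz's theorem it equals $dx'/x'$ for an injective map $x'\colon\ell\cong\C^*\to\C^*$, so it equals $\varpi|_\ell$.

The function $w$ has only countably many critical values. By Morera's theorem, $\Omega$ therefore extends holomorphically to $E\setminus{\rm Cr}$. Near a general point of a curve in ${\rm Cr}$ we have $w-w_0=\zeta^k$ in suitable coordinates $(z,\zeta)$, and Koebe's estimate shows that $\Omega$ is bounded. Thus $\Omega$ is holomorphic on $E$.

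The zero divisor of $\Omega$ lies in the critical levels, so it is supported on the critical loci. If it were non-zero, negative definiteness would give a component $C$ with $K_E\cdot C<0$ and $C^2<0$, that is, a $(-1)$-curve. So $\Omega$ has no zero, and $\iota_V\Omega=dw$ defines a holomorphic vector field $V$ on $E$. It extends $x\,\del/\del x$, and its zero set is ${\rm Cr}$.

The field $iV$ generates a circle action which preserves $\Omega$ and is free on a dense set. At a fixed point the action is linearizable, and its weights must be $(1,-1)$. So there are coordinates with $w-w_0=z_1z_2$ and $\varpi=dz_1/z_1$.

Let $\chi$ be a cut-off function equal to $1$ near $0$. The integral of $\chi(|z_1|)\chi(|z_2|)\,i\varpi\wedge\overline\varpi$ over the local fiber equals $-4\pi\log|w-w_0|+\text{const}$ for $w$ near $w_0$, and is smooth elsewhere. Moreover $\int_{-\delta}^\delta\log|t+is|\,ds-\pi|t|$ is smooth in $t$. So a critical point on the level $c$ contributes $-|t-c|/2$ plus a smooth function to (\ref{eq:mu}). The rest of the integral is smooth in $t$. This proves $(ii)$.

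Finally, a non-negative concave function on $(a,\infty)$ has non-negative slopes. So the integer slope of $\mu$ can drop only finitely many times as $t\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

If $M$ is holomorphically convex with Remmert reduction $\pi\colon M\to M'$, then $H^1(M,\cO_M)=H^0(M',R^1\pi_*\cO_M)$. This is of finite dimension exactly when the coherent sheaf $R^1\pi_*\cO_M$ has finite support, which is condition $(i)$.

If $\dim H^1(M,\cO_M)<\infty$ and $M$ is not holomorphically convex, then $\cO(M)=\C$ by Proposition \ref{prop:convex}. Condition $(ii)$ follows from Propositions \ref{prop:ends}, \ref{prop:planar}, and \ref{prop:arith}.

Conversely, assume $(ii)$. After shrinking the ends slightly, contract successively all $(-1)$-curves in them. This is a locally finite process by \S\ref{section:crit}, and it changes neither $H^1(M,\cO_M)$ nor condition $(ii)$. Each end now contains regular slabs $S$ with $S[3\beta]\neq\emptyset$ outside any given compact set. This is clear if $\beta=0$, and follows from Proposition \ref{prop:crit} if $b=\infty$. So $M$ is exhausted by connected domains $M_k$, each bounded by one level in such a set $S[3\beta]$ for each end.

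Since $\cO(M_k)=\C$, the map $H^1(M,\cO_M)\to\varprojlim H^1(M_k,\cO)$ is injective. It therefore suffices to bound the rank of $H^1(M,\cO_M)\to H^1(M_k,\cO)$ independently of $k$. By Lemma \ref{lem:slabcoh}, the classes in a subspace of codimension at most $2$ are represented by forms $B$ which vanish near $\del M_k$.

For such a form $B$ and a Hermitian metric $\omega$, solve the Dirichlet problem
\[
\del(B-\delbar f)\wedge\omega=0\ \text{ on }M_k,\qquad f=0\ \text{ on }\del M_k.
\]
Put $\eta:=B-\delbar f$. Then $d\eta=\del\eta$ is anti-self-dual. At boundary points, $\eta=c\,\delbar u$ for a function $c$, so the pull-back of $\eta$ to $\del M_k$ is $-\frac i2c\,\theta$. As $d\theta=0$,
\[
\|d\eta\|^2=-\int_{M_k}d\eta\wedge d\overline\eta=-\int_{\del M_k}\eta\wedge d\overline\eta=0.
\]
Thus $\overline\eta$ is a closed holomorphic $1$-form, and $dc\wedge\theta=0$ on $\del M_k$. As the leaves are dense, $c$ is constant on each boundary component. If it vanishes on one of them, then $\eta=0$ by boundary uniqueness. So the forms $\eta$ span a space of dimension at most $1$, and the rank is at most $3$. \qed

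\begin{proof}[Proof of Corollary \ref{cor:main}]
In case $(i)$, $M$ is weakly $1$-complete, and it is Stein unless it contains a compact curve. In case $(ii)$, take on each end $\chi(u)$, where $\chi$ is smooth, convex, zero near $a$, and tends to $\infty$ at $b$. Extended by zero, this is a psh exhaustion function. By \S\ref{section:notation}, in case $(ii)$ there is neither a non-constant holomorphic function nor a strictly psh function.
\end{proof}

\section{Examples}

\subsection{The surfaces in Example \ref{eg:main}}

\begin{proposition}\label{prop:examples}
For the surfaces in Example \ref{eg:main}, $H^1(M,\cO_M)$ is of finite dimension if and only if $(\ref{eq:dioph})$ holds. In this case it is zero for $(C)$, and non-zero for $(A)$ and $(B)$.
\end{proposition}

\begin{proof}
We first check that in case $(C)$ the bundle $[D]$ is unitary flat near $D$. By \cite[Theorem 1.3]{CFSTZ}, $K_X^{-1}=[D]$ has a smooth semi-positive metric. Let $\vp:=-\log|s|^2$ for the canonical section $s$. Both $\vp$ and $\log(1+e^\vp)$ define smooth semi-positive metrics on $[D]$. Their curvature forms have square zero, since $D^2=0$. Hence $d\vp\wedge d^c\vp\wedge dd^c\vp=0$, and the regular levels of $\vp$ are Levi-flat; this observation is due to Brunella \cite{B}.

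Apply Lemma \ref{lem:ph} to $\{c<\vp<c_k\}$, for regular values $c$ and $c_k\to\infty$, with boundary values $0$ and $1$. After normalization, Harnack's inequality yields a positive pluriharmonic function $u$ on the connected set $\{c<\vp<\infty\}$ which vanishes on $\{\vp=c\}$. Then $-u$ extends to a psh function, and $-dd^cu$ is the current of a real divisor supported in $D$. This divisor is non-zero by the maximum principle, and has degree zero on each component of $D$. So it is a positive multiple of $D$. After scaling, $u=-\log|s|$ for a flat metric.

In all three cases, the logarithm of a flat norm, taken with the appropriate sign, gives ends of Grauert type with $b=\infty$. The group $\Lambda$ is generated by $2\pi$ and the arguments of the monodromy of $F$. The levels are torus bundles over the circle with $b_1\geq2$, hence nilmanifolds. The condition $\beta(\Lambda)<\infty$ is equivalent to (\ref{eq:dioph}). So the first assertion follows from Theorem \ref{thm:main} and Proposition \ref{prop:arith}.

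As $\cO(M)=\C$, the group $H^1(M,\Z)$ embeds in $H^1(M,\cO_M)$. It is non-zero for $(A)$ and $(B)$. In case $(C)$, the dual of $H^1(M,\cO_M)$ is the middle term of the exact sequence
\[
\varinjlim_{V\supset D}H^0(V,K_X)\to H^1_c(M,K_M)\to H^1(X,K_X)=0.
\]
The first term vanishes, because $K_X=[-D]$ and holomorphic functions near $D$ are constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:list}}

Let $M$ be as in the theorem, with $\dim H^1(M,\cO_M)<\infty$. By Proposition \ref{prop:examples}, it remains to show that $M$ is of type $(A)$, $(B)$, or $(C)$.

Condition $(ii)$ of Theorem \ref{thm:main} holds. Each end has $b=\infty$, since otherwise $\max(u,t)$ extends to a bounded non-constant psh function. By Propositions \ref{prop:crit} and \ref{prop:normal}, each end is eventually in normal form over a punctured disc, with $n\geq0$ if $r=2$.

If $r=3$ or $n=0$, adding $\{\xi=0\}$ compactifies the end by an elliptic curve. If $n>0$, we use the toric completion by an infinite chain of rational curves over $\xi=0$, as for Kodaira's fiber $I_n$ \cite[Chapter V]{BHPV}. This compactifies the end by a cycle of $n$ rational curves. We obtain a compact surface $X$ with $M=X\setminus D$. Near each connected component $D_j$ of $D$, the bundle $[D_j]$ is unitary flat, and it is non-torsion on $D_j$. The invariant form $dz\wedge d\xi/\xi$, or $dx\wedge d\xi/(x\xi)$, trivializes $K_X\otimes[D]$ near $D$.

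Holomorphic functions near $D_j$ are constant, so $X$ has no non-zero pluricanonical form. By the Enriques--Kodaira classification \cite{BHPV}, there are three cases.

{\it Case 1: $X$ is rational.} By the Hodge index theorem, a non-zero effective divisor $R$ disjoint from $D_1$ has $R^2<0$. Otherwise $R$ and $D_1$ would have linearly equivalent multiples, and $[D_1]|_{D_1}$ would be torsion. In particular, $D$ is connected. As $H^1(X,K_X)=0$, some section of $K_X\otimes[D]$ has no zero on $D$. If its divisor $R$ were non-zero, then $K_X\cdot R=R^2<0$, and some component of $R$ would be a $(-1)$-curve in $M$. So $D\in|K_X^{-1}|$, and $M$ is of type $(C)$.

{\it Case 2: $X$ is ruled over a curve $Y$ of positive genus.} The fibers are trees of rational curves. So each $D_j$ dominates $Y$, both are elliptic, and $D\to Y$ is \'etale. After base change by an isogeny, $D$ splits into disjoint sections of square zero with non-torsion normal bundles. By the Hodge index theorem, any two of them are numerically equivalent. So their difference is pulled back from the base, and their normal bundles are dual to each other. On the other hand, two sections over the same $D_j$ have isomorphic normal bundles, since translations act trivially on ${\rm Pic}^0$. Hence each $D_j$ is itself a section.

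A reducible fiber would contain a $(-1)$-curve disjoint from $D_1$, and hence from $D$. So $X$ is a $\mathbb{P}^1$-bundle. It is split, since $H^1(Y,F)=0$ for non-trivial $F\in{\rm Pic}^0(Y)$. Thus $M$ is of type $(A)$ or $(B)$.

{\it Case 3: $X$ is of class ${\rm VII}$.} The intersection form is negative definite, so $D$ is numerically trivial. Any $(-1)$-curve would therefore lie in $M$, and so $X$ is minimal. Suppose that $b_2(X)>0$. By Enoki's theorem \cite{E}, $X$ is then obtained from a quotient of $\C\times\C^*$ by a map $(z,\xi)\mapsto(\xi^nz+P(\xi),c\,\xi)$, $0<|c|<1$, by adding a cycle over $\xi=0$, and $D$ is this cycle. Its normal bundle has monodromy $c^{\pm1}$ and is not unitary, a contradiction.

So $b_2(X)=0$. The surface $X$ is not elliptic, since otherwise $D$ would lie in fibers and have torsion normal bundle. By Kodaira's theorems \cite{Kod}, $X$ is a Hopf surface $(\C^2\setminus\{0\})/G$, where $G$ has a central subgroup of finite index generated by a contraction. In the normal form of this contraction, the curves of $X$ are images of coordinate axes. As their normal bundles are non-torsion, the two eigenvalues are multiplicatively independent. So the contraction is linear, and $G$ consists of diagonal linear maps. Then $M$ is $(\C^*\times\C^*)/G$ or $(\C^*\times\C)/G$, which is of type $(A)$ or $(B)$. \qed

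\subsection{Ends of finite length}

Let $M$ satisfy Theorem \ref{thm:main} $(ii)$ and contain no $(-1)$-curve, and suppose that all regular levels of its ends are tori. For $r=2$ this means that $n=0$ in (\ref{eq:rank2}) on every regular slab. So there are no critical points, by Proposition \ref{prop:crit}. If $b<\infty$, then $\beta=0$, and the normal form holds on the whole end. The end can therefore be prolonged inside its model to $b=\infty$. The argument of \S7.2 then shows that $M$ is one of the surfaces in Example \ref{eg:main}, or a domain in one of them bounded by Levi-flat tori.

Ends of finite length with Heisenberg levels also occur. Let $\tau=e^{2\pi i\vartheta}$ with $\vartheta$ irrational, and let $n\geq1$. Divide $\C^*\times\{0<|\xi|<1\}$ by $(x,\xi)\mapsto(\xi^nx,\tau\xi)$, and add the cycle over $\xi=0$. The resulting surface $M$ has one end, with $u=\log|\xi|$ and $b=0$. By Theorem \ref{thm:main} and Proposition \ref{prop:arith}, $H^1(M,\cO_M)$ is of finite dimension if $|\tau^k-1|^{1/k}\to1$ as $k\to\infty$, and is not Hausdorff otherwise.

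\end{document}
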